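\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\End}{End}

\title[Non-uniqueness in lattice Yang--Mills theory]{On the non-uniqueness of Gibbs measures\\ for lattice Yang--Mills theory in high dimensions}
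\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Wilson's lattice gauge theory on $\Z^d$ with gauge group $\SU(N)$. The theory has a single Gibbs measure at strong coupling, and it is an old question whether the same is true at weak coupling. We answer this negatively in high dimensions. For $\SU(2)$ and $\SU(3)$ in every dimension $d\ge9$, and for each $\SU(N)$ and $\UU(N)$ above an explicit dimension, there are infinitely many extremal Gibbs measures at all sufficiently weak couplings. In particular, these theories undergo a phase transition.

The measures that we construct break translation invariance. They contain a rigid defect, on which the expected plaquette action stays bounded away from zero as the coupling vanishes. We force the defect by twisted boundary conditions and localize it using reflection positivity in only three of the lattice directions.
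\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the infinite-volume states of lattice Yang--Mills theory at weak coupling. Wilson~\cite{Wilson} introduced the model as a discretization of the gauge theories of particle physics, where the groups of main interest are $\SU(2)$ and $\SU(3)$.

The model is defined as follows. Let $G$ be $\SU(N)$ with $N\ge2$, or $\UU(N)$ with $N\ge1$. Give the complex $N\times N$ matrices the real inner product $\langle A,B\rangle=\re\tr(AB^*)$ and the associated norm $|\cdot|$. A \emph{gauge field} assigns $U_e\in G$ to each oriented edge $e$ of $\Z^d$, with the reversed edge receiving $U_e^{-1}$. For a plaquette (unit square) $p$, let $U_p$ be the ordered product of the four matrices around $p$. The \emph{Wilson action} is the formal sum
\begin{equation}\label{eq:action}
H(U):=\sum_p\re\tr(I-U_p)=\frac12\sum_p|I-U_p|^2 .
\end{equation}
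We consider the Gibbs measures for the weight $e^{-\beta H}$ relative to Haar measure. Small $\beta$ is called \emph{strong coupling} and large $\beta$ is called \emph{weak coupling}.

The \emph{uniqueness problem} asks whether there is only one Gibbs measure, that is, whether the infinite-volume limit is independent of the boundary conditions. The answer is yes at strong coupling~\cite{OS,SZZ}, and in the exactly solvable case $d=2$. At weak coupling in $d\ge3$ the problem is open; see Chatterjee's survey~\cite{Chatterjee}. Mean-field theory~\cite{Wilson,BDI} and simulations~\cite{Creutz} have indicated since the 1970s that the $\SU(N)$ theory has a phase transition in high dimensions. However, we know of no $N$, $d$ and $\beta$ for which it had been shown to have two Gibbs measures on $\Z^d$.

We settle the problem at weak coupling when there is a prime $q$ such that
\begin{equation}\label{eq:dim}\tag{Dim}
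\begin{aligned}
&G=\SU(N),\quad q\mid N,\quad d\ge\max\{9,\,q+6\},\qquad\text{or}\\
&G=\UU(N),\quad\ \ q\nmid N,\quad d\ge\max\{7,\,q+4\}.
\end{aligned}
\end{equation}
This covers, for instance:
\begin{itemize}
\item[(a)] $\SU(2)$, $\SU(3)$, and every $\SU(N)$ with $N$ divisible by $2$ or $3$, in all $d\ge9$;
\item[(b)] every $\SU(N)$ with $N\ge 3$, in all $d\ge N+6$;
\item[(c)] every $\UU(N)$ with $N$ not divisible by $6$, in all $d\ge7$.
\end{itemize}

Our approach comes from the recent work of Adhikari, Gheissari and Peled~\cite{AGP} on sloped height functions. There, twisted periodic boundary conditions force macroscopic defects into the system and destroy reflection positivity in the twisted directions. Reflection positivity survives in the remaining directions once each transverse fiber is regarded as a single spin. This \emph{restricted reflection positivity} yields estimates that are uniform in the size of the fiber, and these make the defects rigid.

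\subsection{Further perspectives}
We point out two reasons for interest in the question.

\smallskip\noindent
(1) The Gibbs measures of~\eqref{eq:action} are gauge invariant, so there is no analogue of the magnetization that could tell them apart. A lattice symmetry may still be broken by a rigid defect, as in Dobrushin's interface states for the Ising model~\cite{Dobrushin}. It is not evident that $\SU(N)$ has a suitable defect. The group is connected and simply connected, so there are no topologically stable flux sheets or magnetic monopoles, and a lattice instanton can shrink and disappear. The defect that we use is, informally, the set on which instanton number fails to be conserved.

\smallskip\noindent
(2) Strong-coupling methods give decay of correlations uniformly over boundary conditions, and one may hope for the same at every $\beta$ in four dimensions. Our results show that a proof of such a statement must make use of the dimension.

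\subsection{Main results}
A measure is \emph{periodic} if it is invariant under a finite-index subgroup of the translations of $\Z^d$.

\begin{thm}[Non-uniqueness]\label{thm:main}
Assume~\eqref{eq:dim}. There is $\beta_0=\beta_0(G,d)$ such that, for every $\beta\ge\beta_0$, lattice Yang--Mills theory on $\Z^d$ with gauge group $G$ has a Gibbs measure that is not periodic, and has infinitely many extremal Gibbs measures.
\end{thm}

The symmetry breaking is visible in the smallest Wilson loops. For $\delta>0$, define the \emph{defect set} of a Gibbs measure $\mu$ by
\[
\mathcal D_\delta(\mu):=\big\{p:\ \mu(|I-U_p|^2)\ge\delta^2\big\}
=\big\{p:\ \mu(\re\tr U_p)\le N-\tfrac12\delta^2\big\}.
\]

\begin{thm}[Rigid defects]\label{thm:defects}
Assume~\eqref{eq:dim}. There are $\delta,C,\beta_0>0$, depending only on $G$ and $d$, such that the following hold for every $\beta\ge\beta_0$.
\begin{enumerate}
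\item (Existence) There is a Gibbs measure $\mu$, invariant under translations in the first three coordinate directions, with $\mathcal D_\delta(\mu)\neq\emptyset$.
\item (Zero density) For every Gibbs measure $\mu$, each box of side $M$ contains at most $CM^{d-1}$ plaquettes of $\mathcal D_\delta(\mu)$.
\end{enumerate}
\end{thm}

We make two comments on the scope of these results. The phase transition proved here is the passage from one Gibbs measure to many. We do not prove deconfinement, non-analyticity of the free energy, or non-uniqueness among translation-invariant measures. Also, we do not expect the dimensions in~\eqref{eq:dim} to be optimal, and the method says nothing about $d=4$.

\subsection{Related work}

\subsubsection*{Abelian groups}
The closest earlier result is due to Borgs~\cite{Borgs}, who constructed a non-translation-invariant Gibbs measure with localized magnetic flux for finite abelian groups in four dimensions at weak coupling. His proof is by a convergent expansion, which relies on the discreteness of the group. For $\UU(1)$ in four dimensions, Guth~\cite{Guth} and Fr\"ohlich--Spencer~\cite{FS} proved a deconfinement transition.

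\subsubsection*{Non-abelian Lie groups}
Borgs and Seiler~\cite{BS} proved that the center symmetry is broken at high physical temperature. In their setting one lattice direction is a short cycle, and the order parameter is a loop winding around it. Van Enter and Shlosman~\cite{vES} proved first-order transitions when the Wilson action is replaced by a sufficiently nonlinear function of the plaquette. Neither result applies to~\eqref{eq:action} on $\Z^d$.

\subsubsection*{Defects in spin systems}
Restricted reflection positivity was introduced by Shlosman and Vignaud~\cite{SV} for a single flat interface, and was developed for sloped boundary conditions in~\cite{AGP}. For continuous spins, Fr\"ohlich and Pfister~\cite{FP} discussed the possibility of rigid vortex sheets in the XY model. Garban and de Montgolfier~\cite{GdM} recently studied low-temperature Gibbs measures of the spin $O(N)$ model through lattice harmonic maps.

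\subsection{Proof ideas}

\noindent\emph{Challenges.}
In~\cite{AGP} the heights are integers, and a Peierls-type map combined with the chessboard estimate gives each layer a dominant height. Here the variables are continuous, and we know of no energy barrier that prevents a defect from sliding. There is also no local order parameter that reveals, from a distance, where the defect is.

\medskip\noindent\emph{Twisted boundary conditions.}
We work on $\Z^3\times X$, where $X$ is a large closed manifold that is locally isomorphic to $\Z^{d-3}$. A twist in the sense of 't~Hooft~\cite{tHooft} forces a four-torus in $X$ to carry a fractional instanton number~\cite{vanBaal}. We choose $X$ so that this torus has finite order in homology, which forces the instanton number of a smooth field to vanish. Hence every field on $X$ is singular somewhere. Obstructions of this type are known in topology from the period--index problem~\cite{Woodward,AW}.

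\medskip\noindent\emph{Restricted reflection positivity.}
As in~\cite{AGP}, we view the field on a fiber $\{x\}\times X$ as one spin and reflect only in the untwisted directions. In place of the chessboard estimate we prove an infrared bound. It applies to every gauge-invariant Lipschitz function of the fiber, after a small Gaussian noise is added to the field. The outcome is that every such function has variance at most $2/\beta$ times its squared Lipschitz constant, however large $X$ is.

\medskip\noindent\emph{Localizing the defect.}
A typical field has many small thermal singularities, so one singular plaquette proves nothing. We show that topology forces singularities at every scale. We detect these with a hierarchy of functions whose Lipschitz constants decay geometrically. By the variance bound, the maximal expectation increases by only $O(\beta^{-1/2})$ from the bottom of the hierarchy to the top. At the top it is bounded below by a constant. So some \emph{deterministic} plaquette has expected action of order one. We center $X$ at that plaquette and let its size tend to infinity.

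\section{Background on Gibbs measures, twists and bundles}

Throughout, $C$ denotes a constant that depends only on $G$, $q$ and $d$ and may change from line to line. We set $n:=d-3$.

\subsection{Gibbs measures}
A probability measure on gauge fields is a \emph{Gibbs measure} if it satisfies the DLR condition for every finite edge set $\Lambda$. This means that, given the field off $\Lambda$, the field on $\Lambda$ has density proportional to $e^{-\beta H_\Lambda}$ relative to Haar measure. Here $H_\Lambda$ is the part of the action involving edges of $\Lambda$.

We use two standard facts~\cite{Georgii}. Every Gibbs measure is a mixture of extremal ones. The DLR condition for $\Lambda$ passes to weak limits, even if $H_\Lambda$ varies along the sequence, provided that it is continuous and converges uniformly.

\subsection{Twists}\label{sec:twists}
Let $Z\subset G$ be the group of scalar matrices given by the $N$th roots of unity if $G=\SU(N)$, and by the $q$th roots of unity if $G=\UU(N)$. Put $\bar G:=G/Z$. We write $Z$ additively when it is the coefficient group of cohomology.

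A \emph{twist} on a finite cubical complex $X$ is a cellular $2$-cocycle $z=(z_p)$ with values in $Z$. The \emph{twisted theory on $\Z^3\times X$} is obtained from~\eqref{eq:action} by replacing $U_p$ with $z_pU_p$ for each plaquette $p$ that lies in a fiber $\{x\}\times X$. All other plaquettes are untwisted.

The twist is locally invisible. Indeed, on a contractible subcomplex $Q\subset X$, the cocycle $z$ is the coboundary of a $Z$-valued $1$-cochain $(\zeta_e)$. Replace $U_e$ by $\zeta_eU_e$ in every fiber. Since $\zeta_e$ is central, this turns the twisted action on $\Z^3\times Q$ into the untwisted one. We call this substitution \emph{untwisting}.

\subsection{Bundles}\label{sec:bundles}
A principal $\bar G$-bundle $\mathcal P$ over a finite cell complex $Y$ has an \emph{obstruction class} $w(\mathcal P)\in H^2(Y;Z)$, represented as follows. Lift $\mathcal P$ to a $G$-bundle over the $1$-skeleton. For each $2$-cell, take a section of $\mathcal P$ over the cell and lift it along the boundary. The lift returns multiplied by an element of $Z$, which is the value of the cocycle on that cell.

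This class is natural under pullbacks and under homomorphisms of central extensions. We need the following standard facts (see, e.g.,~\cite{Woodward}). Sign conventions will not matter.
\begin{itemize}
\item[(B1)] For the extension $\Z/q\to\UU(1)\to\UU(1)$ given by the $q$th power, the obstruction class of a line bundle is $\pm c_1$ modulo $q$.
\item[(B2)] If $G=\SU(N)$ and $H^3(Y;\Z)$ is torsion free, then $\mathcal P$ is the projectivization of a complex vector bundle $E$ of rank $N$, with $c_1(E)\equiv\pm w(\mathcal P)$ modulo $N$. The bundle $\End E$ is associated with $\mathcal P$ by conjugation, and
\[
c_2(\End E)=2Nc_2(E)-(N-1)c_1(E)^2 .
\]
\end{itemize}

\section{Reflection positivity and concentration within a fiber}\label{sec:RP}

In this section $X$ is any finite cubical complex and $z$ is any twist. Fix an orientation of each edge of $X$. Let $\mathcal V$ be the Euclidean space of all assignments of complex $N\times N$ matrices to these edges. A gauge transformation $g=(g_u)_{u\in V(X)}$, with $g_u\in G$, acts on $\mathcal V$ by the isometry $(g\cdot B)_{uv}=g_uB_{uv}g_v^{-1}$. For a gauge field on $\Z^3\times X$, let $A_x\in\mathcal V$ be its restriction to $\{x\}\times X$.

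By \emph{thermal noise} on a Euclidean space we mean a centered Gaussian vector $\xi$ with covariance $\beta^{-1}\mathrm{Id}$, independent of everything else. The Gaussian Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\Var f(a+\xi)\le\Lip(f)^2/\beta\qquad\text{for every deterministic }a .
\end{equation}
The result of this section is that $a$ may be replaced by the field in a fiber, at the cost of a factor $2$.

\begin{thm}\label{thm:variance}
For every $\beta>0$, the twisted theory on $\Z^3\times X$ has a $\Z^3$-invariant Gibbs measure $\nu$ with the following property. If $A_0$ is sampled from $\nu$ and $\xi$ is thermal noise on $\mathcal V$, then every gauge-invariant Lipschitz function $f:\mathcal V\to\R$ satisfies
\[
\Var f(A_0+\xi)\le2\Lip(f)^2/\beta .
\]
\end{thm}

We prove this by approximation from tori. Let $\mathcal B$ be the separable Banach space of continuous gauge-invariant real functions on $G^{E(X)}$, with the supremum norm. For $\Phi\in\mathcal B$ and $M\ge4$, let $\nu_{M,\Phi}$ be the measure on gauge fields on $(\Z/M\Z)^3\times X$ with weight
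\[
\exp\Big(-\beta H+\sum_x\Phi(A_x)\Big),
\]
where $H$ is the twisted action. The perturbation $\Phi$ will serve to select a phase.

\subsection{An infrared bound in one direction}
Cut $(\Z/M\Z)^3\times X$ into the slices $\{x_1=t\}$. Let $\omega_t$ be the field on the edges inside slice $t$. It is an element of the Euclidean space $\mathcal W$ of matrix-valued functions on the edges of a slice.

The next lemma extends the infrared bound of Fr\"ohlich--Simon--Spencer~\cite{FSS} from linear to Lipschitz observables. A transfer-matrix infrared bound for a particular nonlinear observable, the Polyakov loop, appears in~\cite{BS}.

\begin{lem}\label{lem:IR}
Let $f:\mathcal W\to\R$ be Lipschitz and invariant under the gauge transformations of a slice. Put $F(\omega):=\E f(\omega+\xi)$, where $\xi$ is thermal noise on $\mathcal W$. For $k\in\frac{2\pi}M\Z\setminus2\pi\Z$,
\[
\sum_{t=0}^{M-1}\cos(kt)\,\nu_{M,\Phi}\big(F(\omega_0)F(\omega_t)\big)\le\frac{\Lip(f)^2}{2\beta(1-\cos k)} .
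\]
\end{lem}

\begin{proof}
\emph{The transfer operator.}
Let $g_t$ be the field on the edges from slice $t$ to slice $t+1$. The plaquettes between slices are untwisted. Hence the weight of a configuration is proportional to
\[
\prod_t\rho(\omega_t)^2\exp\big(\beta\langle\omega_t,g_t\cdot\omega_{t+1}\rangle\big),
\]
where $\rho$ is positive, continuous and gauge invariant. The twist and $\Phi$ enter only through $\rho$.

Let $K$ be the operator, on the real $L^2$ space of Haar measure on slice fields, with kernel
\[
K(\omega,\omega'):=\rho(\omega)\,e^{\beta\langle\omega,\omega'\rangle}\rho(\omega').
\]
Reflection positivity in the first direction is the identity
\[
(u,Ku)=\sum_{j\ge0}\frac{\beta^j}{j!}\Big|\int u(\omega)\rho(\omega)\,\omega^{\otimes j}\,d\omega\Big|^2 .
\]
As polynomials are dense, this is strictly positive for $u\ne0$ (cf.~\cite{Luscher77}). Since the kernel is continuous, $K$ is also trace class.

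Let $\Pi$ be the projection onto gauge-invariant functions. It commutes with $K$. It also commutes with multiplication by $F$, which is gauge invariant because $\xi$ is isotropic. Integrating out $g_t$ produces the kernel of $K\Pi$.

Choose an orthonormal eigenbasis $(u_a)$ of $K$ in the range of $\Pi$, with eigenvalues $\lambda_a>0$. Write $F_{ab}:=(u_a,Fu_b)$ and $\mathcal Z:=\sum_a\lambda_a^M$. Then
\begin{equation}\label{eq:spectral}
\nu_{M,\Phi}\big(F(\omega_0)F(\omega_t)\big)=\frac1{\mathcal Z}\sum_{a,b}\lambda_a^{M-t}\lambda_b^{t}F_{ab}^2,\qquad0\le t<M .
\end{equation}

\smallskip\noindent\emph{A sum rule.}
Define the following square-integrable functions of $\xi$:
\[
\psi_\omega(\xi):=\rho(\omega)\,e^{\beta\langle\omega,\xi\rangle-\beta|\omega|^2/2},\qquad
\chi_\omega(\xi):=f(\xi-\omega)\,\psi_\omega(\xi).
\]
Completing the square shows that $\E[h(\xi)\psi_\omega\psi_{\omega'}]=K(\omega,\omega')\,\E h(\xi+\omega+\omega')$ for $h$ of polynomial growth. Therefore
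\begin{align*}
\E[\psi_\omega\psi_{\omega'}]&=K(\omega,\omega'),\\
\E[\chi_\omega\psi_{\omega'}]&=K(\omega,\omega')F(\omega'),\\
\E[\chi_\omega\chi_{\omega'}]&=K(\omega,\omega')\big(F(\omega)F(\omega')+c(\omega,\omega')\big),
\end{align*}
where $c(\omega,\omega'):=\Cov\big(f(\omega+\xi),f(\omega'+\xi)\big)$. By~\eqref{eq:poincare}, $|c|\le\Lip(f)^2/\beta$.

Let $K_c$ be the operator with kernel $K(\omega,\omega')c(\omega,\omega')$. Set $\Psi_a:=\int u_a(\omega)\psi_\omega\,d\omega$ and $\Xi_a:=\int u_a(\omega)\chi_\omega\,d\omega$. The first identity says that the $\lambda_b^{-1/2}\Psi_b$ are orthonormal. The second says that $\E[\Xi_a\Psi_b]=\lambda_aF_{ab}$. Bessel's inequality and the third identity now give
\[
\sum_b\frac{\lambda_a^2}{\lambda_b}F_{ab}^2\le\E[\Xi_a^2]=\sum_b\lambda_bF_{ab}^2+(u_a,K_cu_a).
\]

Multiply by $\lambda_a^{M-1}$ and sum over $a$. The kernels of $K$ and of $K^{M-1}\Pi$ are pointwise positive, so
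\[
\sum_a\lambda_a^{M-1}(u_a,K_cu_a)=\Tr(K^{M-1}\Pi K_c)\le\|c\|_\infty\,\mathcal Z .
\]
In particular, all the resulting sums converge absolutely. Symmetrizing in $a$ and $b$, we obtain
\begin{equation}\label{eq:sumrule}
\frac1{2\mathcal Z}\sum_{a,b}(\lambda_a^M-\lambda_b^M)\Big(\frac{\lambda_a}{\lambda_b}-\frac{\lambda_b}{\lambda_a}\Big)F_{ab}^2\le\frac{\Lip(f)^2}\beta .
\end{equation}
Every term on the left is non-negative.

\smallskip\noindent\emph{Fourier transform.}
With $r:=\lambda_b/\lambda_a$, we have
\[
\sum_{t=0}^{M-1}e^{ikt}\lambda_a^{M-t}\lambda_b^t=\frac{\lambda_a^M-\lambda_b^M}{1-re^{ik}},
\qquad
\re\Big(\frac1{1-re^{ik}}-\frac1{1-r^{-1}e^{ik}}\Big)=\frac{r^{-1}-r}{r+r^{-1}-2\cos k}.
\]
Insert these into~\eqref{eq:spectral} and symmetrize. The sum in the lemma becomes the left side of~\eqref{eq:sumrule} with each term divided by $r+r^{-1}-2\cos k$. This divisor is at least $2(1-\cos k)$.
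\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
Let $f:\mathcal V\to\R$ be gauge invariant and $1$-Lipschitz. Put $F:=\E f(\cdot+\xi)$, which we regard as an element of $\mathcal B$. For $k=(k_1,k')\in\frac{2\pi}M(\Z/M\Z)^3$, set
\[
S(k):=\sum_xe^{ik\cdot x}\,\nu_{M,\Phi}\big(F(A_0)F(A_x)\big).
\]
The expectation here is even in each coordinate of $x$.

For $h:(\Z/M\Z)^2\to\R$, consider the function on $\mathcal W$ that applies $f$ to each fiber $x'$ of the slice and sums the results with weights $h(x')$. It is gauge invariant, with Lipschitz constant at most $\|h\|_2$. Apply Lemma~\ref{lem:IR} to it with $h(x')=\cos(k'\cdot x')$ and with $h(x')=\sin(k'\cdot x')$, and add the two bounds. After dividing by $M^2$ we get
\[
S(k)\le\frac1{2\beta(1-\cos k_1)}\qquad\text{whenever }k_1\ne0 .
\]

The same holds with $k_2$ or $k_3$ in place of $k_1$. Writing $k=2\pi j/M$ with $0<\|j\|_\infty\le M/2$, we deduce that $S(k)\le M^2/(16\beta\|j\|_\infty^2)$. At most $26r^2$ vectors $j\in\Z^3$ have $\|j\|_\infty=r$. Hence, with $\bar F:=M^{-3}\sum_xF(A_x)$,
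\begin{equation}\label{eq:zero-mode}
\Var_{\nu_{M,\Phi}}F(A_0)=\Var_{\nu_{M,\Phi}}\bar F+M^{-3}\sum_{k\ne0}S(k)\le\Var_{\nu_{M,\Phi}}\bar F+\frac1\beta .
\end{equation}
This is the step that requires three untwisted directions.

We remove the first term by a classical convexity argument~\cite{Israel}. Let $P_M(\Phi)$ be $M^{-3}$ times the logarithm of the partition function of $\nu_{M,\Phi}$. These functions are convex and $1$-Lipschitz on $\mathcal B$, and $P_M(0)$ is bounded in $M$. Along a subsequence they therefore converge pointwise to a convex continuous function $P$.

Mazur's theorem~\cite[Theorem 1.20]{Phelps} states that such a function on a separable Banach space is G\^ateaux differentiable on a dense set. Fix $\Phi$ in this set. Along the subsequence,
\[
M^{-3}\log\nu_{M,\Phi}\big(e^{sM^3\bar F}\big)\longrightarrow P(\Phi+sF)-P(\Phi),
\]
and the limit is differentiable at $s=0$. By the Chernoff bound, $\bar F$ converges in probability to a constant. As $\bar F$ is bounded, its variance tends to zero.

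Let $\nu_\Phi$ be a weak limit of $\nu_{M,\Phi}$ along a further subsequence. By~\eqref{eq:zero-mode}, it satisfies $\Var F(A_0)\le1/\beta$ for all $f$ as above. Finally, let $\Phi\to0$ within the dense set and let $\nu$ be a weak limit point of $\nu_\Phi$. Then $\nu$ is a $\Z^3$-invariant Gibbs measure of the twisted theory and satisfies the same bound. By~\eqref{eq:poincare},
\[
\Var f(A_0+\xi)=\Var F(A_0)+\E\Var\big(f(A_0+\xi)\mid A_0\big)\le2/\beta.\qedhere
\]
\end{proof}

\section{Constructing a twist with no smooth gauge field}\label{sec:topology}

From now on we assume~\eqref{eq:dim}. In this section we choose the fiber and the twist.

\subsection{The fiber}
Let $\sigma$ be the linear map of $\R^{n-1}$ that cyclically permutes $\e_1,\dots,\e_q$ and fixes the other standard basis vectors. Put $\mathbf 1:=\e_1+\dots+\e_q$ and
\[
\Lambda_0:=\Big\{\sum_{j=1}^qa_j\e_j:\ a_j\in\Z,\ \sum_ja_j=0\Big\},\qquad
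\Lambda:=\Lambda_0\oplus\Z\mathbf 1\oplus\bigoplus_{q<j<n}\Z\e_j .
\]
The lattice $\Lambda$ is $\sigma$-invariant and has finite index in $\Z^{n-1}$.

For an integer $L\ge400n$, let $\Gamma\cong\Lambda\rtimes\Z$ be the group of isometries of $\R^{n-1}\times\R$ generated by the translations in $L\Lambda$ and by the map $(y,s)\mapsto(\sigma y,s+L)$. Define
\[
X=X_L:=\R^n/\Gamma .
\]
Thus $X$ is the mapping torus of $\sigma$ acting on $\R^{n-1}/L\Lambda$.

The group $\Gamma$ preserves the cubical lattice, and each of its non-identity elements moves every point by at least $L$. So $X$ is a closed flat manifold tiled by unit cubes. Its volume is at most $CL^n$, and its balls of radius at most $L/4$ are Euclidean. We write $X^{(n-1)}$ for its $(n-1)$-skeleton.

\begin{prop}\label{prop:topology}
There are a constant $\eps_0>0$, independent of $L$, and a twist $z$ on $X_L$ with the following property. Let $U$ be a gauge field on $X_L$, and let $X'$ be a subcomplex all of whose plaquettes satisfy $|I-z_pU_p|\le\eps_0$. Then the inclusion of $X^{(n-1)}$ into $X$ is not homotopic to a map with image in $X'$.
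\end{prop}

\subsection{The obstruction}

\begin{lem}\label{lem:obstruction}
There is a class $w\in H^2(X;Z)$ such that no principal $\bar G$-bundle over $X^{(n-1)}$ has obstruction class equal to the restriction of $w$ or of $-w$.
\end{lem}

\begin{proof}
Define $\alpha:\Lambda\to\Z/q$ by $\alpha(\sum a_j\e_j)=\sum ja_j$ on $\Lambda_0$, and by $\alpha=0$ on the other summands. It is $\sigma$-invariant because $\sum a_j=0$. Let $\gamma_1,\gamma_2,\gamma_3:\Lambda\to\Z$ be the coefficients of $\mathbf 1,\e_{q+1},\e_{q+2}$, which are also $\sigma$-invariant. (We need $\gamma_2,\gamma_3$ only for $\SU(N)$, where $n\ge q+3$.) Extend these homomorphisms to $\Gamma$ by zero on the factor $\Z$, and view them as classes in the first cohomology of $X$.

The vector $a:=\e_2-\e_1\in\Lambda_0$ satisfies
\begin{equation}\label{eq:a}
\alpha(a)=1,\qquad a+\sigma a+\dots+\sigma^{q-1}a=0 .
\end{equation}

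\smallskip\noindent\emph{The case $G=\SU(N)$.}
Regard $\frac Nq\alpha$ as a class with coefficients in $\Z/N$, and set
\[
w:=\tfrac Nq\alpha\smile\gamma_1+\gamma_2\smile\gamma_3\in H^2(X;\Z/N).
\]
Let $\iota:\T^4\to\R^{n-1}/L\Lambda\subset X$ be the torus spanned by $La,L\mathbf 1,L\e_{q+1},L\e_{q+2}$. Its class in $H_4(\R^{n-1}/L\Lambda)\cong\bigwedge^4\Lambda$ is $a\wedge\mathbf 1\wedge\e_{q+1}\wedge\e_{q+2}$. In a mapping torus, a cycle is homologous to its image under $\sigma$. So~\eqref{eq:a} gives $q\,\iota_*[\T^4]=0$ in $H_4(X;\Z)$.

Deform $\iota$ into $X^{(n-1)}$. Since $n-1\ge5$, the relation $q\,\iota_*[\T^4]=0$ also holds in $H_4(X^{(n-1)};\Z)$.

Suppose that $\mathcal P$ is a bundle over $X^{(n-1)}$ with class $\pm w$. Let $\theta_0,\dots,\theta_3$ be the standard basis of $H^1(\T^4;\Z)$. Then $\iota^*w$ is the reduction modulo $N$ of
\[
\kappa:=\tfrac Nq\,\theta_0\theta_1+\theta_2\theta_3,\qquad\text{and}\qquad \kappa^2[\T^4]=2N/q .
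\]
By (B2), $\iota^*\mathcal P$ is the projectivization of a vector bundle $E$. After tensoring with a line bundle, we may assume that $c_1(E)=\pm\kappa$.

The integral class $c_2(\End E)$ is pulled back from $X^{(n-1)}$, where $\iota_*[\T^4]$ has finite order. It therefore vanishes on $[\T^4]$:
\[
0=2N\,c_2(E)[\T^4]-(N-1)\,\frac{2N}q .
\]
Thus $(N-1)/q$ is an integer, which contradicts $q\mid N$.

\smallskip\noindent\emph{The case $G=\UU(N)$.}
Set $w:=\alpha\smile\gamma_1\in H^2(X;\Z/q)$. Let $\iota$ be the two-torus spanned by $La$ and $L\mathbf 1$, on which $w$ takes the value $\pm1$. As above, its class has finite order in $H_2(X^{(n-1)};\Z)$, because $n-1\ge3$.

The character $\det^q$ descends to $\bar G$, so a bundle $\mathcal P$ with class $\pm w$ determines a line bundle. The determinant acts on $Z$ as multiplication by $N$. By naturality and (B1), the line bundle has $c_1\equiv\pm Nw$ modulo $q$. But $c_1$ vanishes on homology classes of finite order, which contradicts $q\nmid N$.
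\end{proof}

\subsection{From lattice fields to bundles}
Fix a twist $z$ that represents $w$. The following is a version of the constructions of L\"uscher~\cite{Luscher82} and Phillips--Stone~\cite{PS}.

\begin{lem}\label{lem:bundle}
There is $\eps_0>0$, depending only on $G$, $Z$ and $n$, with the following property. If $|I-z_pU_p|\le\eps_0$ for all plaquettes of a subcomplex $X'$, then $X'$ carries a principal $\bar G$-bundle with obstruction class $\pm w|_{X'}$.
\end{lem}

\begin{proof}
Give $\bar G$ the quotient metric, which is bi-invariant. Choose a vertex $v(c)$ in each closed cell $c$ of $X'$. For each proper face $c'$ of $c$, let $U_{cc'}$ be the product of $U$ along a shortest lattice path from $v(c)$ to $v(c')$, and let $\bar U_{cc'}$ be its image in $\bar G$.

A loop of bounded length in a cube can be contracted across boundedly many plaquettes. Each $U_p$ is within $\eps_0$ of the identity in $\bar G$. Hence
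\begin{equation}\label{eq:almost}
\dist(\bar U_{cc'}\bar U_{c'c''},\bar U_{cc''})\le C\eps_0\qquad\text{for }c''\subsetneq c'\subsetneq c .
\end{equation}

We construct continuous maps $g_{cc'}:c'\to\bar G$, uniformly within $C\eps_0$ of $\bar U_{cc'}$, such that
\begin{equation}\label{eq:cocycle}
g_{cc'}\,g_{c'c''}=g_{cc''}\quad\text{on }c''.
\end{equation}
We use induction on $\dim c$ and, for fixed $c$, on $\dim c'$. If $c'$ is a vertex, set $g_{cc'}:=\bar U_{cc'}$. Otherwise,~\eqref{eq:cocycle} prescribes $g_{cc'}=g_{cc''}g_{c'c''}^{-1}$ on each proper face $c''$ of $c'$. These prescriptions agree on common faces, by the instances of~\eqref{eq:cocycle} already established. By~\eqref{eq:almost} they lie within $C\eps_0$ of $\bar U_{cc'}$. For small $\eps_0$ we can therefore extend them over $c'$ by coning in exponential coordinates around $\bar U_{cc'}$. The induction has at most $n^2$ stages, so the constants stay bounded.

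By~\eqref{eq:cocycle}, the maps $g_{cc'}$ glue the trivial bundles $c\times\bar G$ into a bundle over $X'$. Over the $1$-skeleton the gluing maps are the constants $\bar U_{cc'}$, so the matrices $U_{cc'}$ define a lift to a $G$-bundle.

Consider the identity section over a plaquette $p$. In the trivialization of each edge of $p$, it is constant up to an error $C\eps_0$. Its lift around $\partial p$ therefore returns multiplied by an element of $Z$ that is within $C\eps_0$ of a conjugate of $U_p^{\pm1}$, where the sign is fixed by convention. For small $\eps_0$ this element must be $z_p^{\mp1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:topology}]
Suppose that the inclusion is homotopic to a map $\phi:X^{(n-1)}\to X'$. The pullback under $\phi$ of the bundle from Lemma~\ref{lem:bundle} has obstruction class $\pm w$ on $X^{(n-1)}$. This contradicts Lemma~\ref{lem:obstruction}.
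\end{proof}

\section{Localizing the defect}\label{sec:localize}

We now combine the two previous sections.

\begin{prop}\label{prop:localize}
There are $\delta,\beta_0>0$, independent of $L$, such that the following holds for $\beta\ge\beta_0$. Let $\nu$ be the measure given by Theorem~\ref{thm:variance} for $(X_L,z)$. Then some plaquette $p$ of $\{0\}\times X_L$ satisfies $\nu(|I-z_pU_p|)\ge\delta$.
\end{prop}

\subsection{A hierarchy of Lipschitz functions}
The construction below is a Lipschitz version of the multiscale classification of sparse errors, as used for example by G\'acs~\cite{Gacs}.

Put $R_k:=20^kn$, and let $J$ be the largest integer with $R_J\le L/20$. Let $Y_0$ be the set of all vertices of $X$. For $1\le k\le J$, let $Y_k$ be a maximal set of vertices at mutual distance at least $R_k$. Every vertex is then within $R_k$ of $Y_k$. Comparing volumes gives
\begin{equation}\label{eq:count}
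|Y_J|\le C,\qquad\big|\{u\in Y_k:\dist(u,y)\le2R_{k+1}\}\big|\le C\quad\text{for }k<J,\ y\in X .
\end{equation}

For a vertex $y$, let $Q_y$ be the cube $y+[-1,1]^n$. Let $\mathcal F_y$ be the set of $G$-valued fields on $Q_y$ with $z_pU_p=I$ for all $p\subset Q_y$. It is compact and gauge invariant, and it is non-empty by untwisting.

\begin{defn}
For $B\in\mathcal V$ and $y\in Y_0$, let $f_{0,y}(B)$ be the Euclidean distance from $B|_{Q_y}$ to $\mathcal F_y$. For $y\in Y_{k+1}$, let
\[
f_{k+1,y}(B):=\max_{u,v}\ \tfrac12\big(f_{k,u}(B)+f_{k,v}(B)\big),
\]
where the maximum is over all $u,v\in Y_k$ that are within $2R_{k+1}$ of $y$ and satisfy $\dist(u,v)>6R_k$.
\end{defn}

\begin{lem}\label{lem:lipschitz}
The function $f_{k,y}$ is gauge invariant, depends only on the edges contained in the ball of radius $3R_k$ around $y$, and satisfies $\Lip(f_{k,y})\le2^{-k/2}$.
\end{lem}

\begin{proof}
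All three claims hold for $k=0$. The first two propagate because $2R_{k+1}+3R_k\le3R_{k+1}$. If $\dist(u,v)>6R_k$, then $f_{k,u}$ and $f_{k,v}$ depend on disjoint sets of coordinates. Their average thus has Lipschitz constant at most $2^{-k/2}/\sqrt2$, and taking a maximum preserves this bound.
\end{proof}

\subsection{The top of the hierarchy}
Set $\eta:=\eps_0/8$. The next statement is deterministic.

\begin{lem}\label{lem:top}
For every $B\in\mathcal V$, we have $\max_{y\in Y_J}f_{J,y}(B)\ge\eta$.
\end{lem}

\begin{proof}
Let $D_k:=\{y\in Y_k:f_{k,y}(B)\ge\eta\}$, and suppose that $D_J=\emptyset$. By downward induction on $k$ we construct maps $\phi_k:X^{(n-1)}\to X$, homotopic to the inclusion, whose images are at distance at least $2R_k$ from $D_k$. For $k=J$ we take the inclusion.

Suppose that $\phi_{k+1}$ is given. Call $u\in D_k$ \emph{isolated} if no $v\in D_k$ satisfies $6R_k<\dist(u,v)\le R_{k+1}$. If $u$ is not isolated, pick such a $v$ and a point $y\in Y_{k+1}$ within $R_{k+1}$ of $u$. The pair $u,v$ appears in the definition of $f_{k+1,y}$, so $y\in D_{k+1}$. Hence every non-isolated point of $D_k$ is at distance at least $R_{k+1}=20R_k$ from the image of $\phi_{k+1}$.

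Choose a maximal family of isolated points with mutual distances greater than $6R_k$. By isolation, these distances exceed $20R_k$. The balls of radius $8R_k$ around the chosen points are thus disjoint. Every isolated point is within $6R_k$ of one of the centers.

The domain of $\phi_{k+1}$ has dimension $n-1$. By general position, we can make it miss the centers by a homotopy that moves each point less than $R_k$. We then push its image radially out of each open ball, and call the resulting map $\phi_k$. Its image is at distance at least $2R_k$ from all isolated points. No point has moved by more than $9R_k$, so the image is at distance at least $11R_k$ from the other points of $D_k$. This completes the induction.

Let $X'$ be the union of the closed unit $n$-cubes that meet the image of $\phi_0$. Since $\sqrt n<2R_0$, every vertex $y$ of $X'$ has $f_{0,y}(B)<\eta$. For each edge $e$, let $U_e$ be a point of $G$ nearest to $B_e$. On $Q_y$, the field $U$ is then within $2\eta$ of an element of $\mathcal F_y$ on every edge. So $|I-z_pU_p|\le8\eta=\eps_0$ for each plaquette of $X'$. This contradicts Proposition~\ref{prop:topology}.
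\end{proof}

\subsection{Descending the hierarchy}

\begin{proof}[Proof of Proposition~\ref{prop:localize}]
Let $B:=A_0+\xi$, and put $m_k:=\max_{y\in Y_k}\E f_{k,y}(B)$. By Theorem~\ref{thm:variance} and Lemma~\ref{lem:lipschitz}, $\Var f_{k,y}(B)\le2^{1-k}/\beta$. Thus, for every non-empty $Y\subset Y_k$,
\begin{equation}\label{eq:max}
\E\max_{u\in Y}f_{k,u}(B)\le m_k+\Big(\sum_{u\in Y}\Var f_{k,u}(B)\Big)^{1/2}\le m_k+\big(2^{1-k}|Y|/\beta\big)^{1/2}.
\end{equation}

The function $f_{k+1,y}$ is at most the maximum of the $f_{k,u}$ that enter its definition. So~\eqref{eq:count} and~\eqref{eq:max} give
\[
m_{k+1}\le m_k+C2^{-k/2}\beta^{-1/2}.
\]
Sum over $k$, apply~\eqref{eq:max} once more with $Y=Y_J$, and use Lemma~\ref{lem:top}. We obtain
\begin{equation}\label{eq:m0}
\eta\le m_0+C\beta^{-1/2},
\end{equation}
with $C$ independent of $L$.

It remains to bound $m_0$ by plaquette expectations. Given a $G$-valued field $U$, untwist $Q_y$ and compare $U$ with the flat field that agrees with it on a spanning tree of $Q_y$. Each remaining edge closes a loop that can be contracted across boundedly many plaquettes. Hence $f_{0,y}(U)\le C\sum_{p\subset Q_y}|I-z_pU_p|$. Adding the noise changes $f_{0,y}$ by at most the norm of $\xi|_{Q_y}$, whose mean is at most $C\beta^{-1/2}$. Therefore
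\[
m_0\le C\max_p\nu(|I-z_pU_p|)+C\beta^{-1/2}.
\]
For large $\beta$, this and~\eqref{eq:m0} prove the proposition.
\end{proof}

\section{Infinite volume and the density of defects}

\subsection{Defects have zero density}
We transfer a chessboard estimate from the torus to an arbitrary Gibbs measure at a surface-order cost, in the spirit of~\cite[Section 4]{AGP}.

\begin{lem}\label{lem:density}
For every $\delta>0$ there is $\beta_1$ such that the following holds for $\beta\ge\beta_1$. For every Gibbs measure $\mu$ on $\Z^d$, each box of side $M$ contains at most $C\delta^{-2}M^{d-1}$ plaquettes of $\mathcal D_\delta(\mu)$.
\end{lem}

\begin{proof}
Enlarging the box slightly, we may take it to be a translate of $\{0,\dots,M-1\}^d$ with $M\ge4$ even. Identify it with the vertex set of the untwisted torus $(\Z/M\Z)^d$. Let $\mu_M$ be the Wilson measure on this torus, and $\mathcal Z_M$ its partition function relative to Haar probability measure.

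Consider the laws of the field on the edges of the box under $\mu$ and under $\mu_M$. At most $CM^{d-1}$ plaquettes contain both an edge of the box and an edge outside it. So each of the two laws has a density between $e^{-C\beta M^{d-1}}$ and $e^{C\beta M^{d-1}}$ relative to the measure with free boundary conditions.

For a unit $d$-cube $Q$, put $h_Q:=\frac12\sum_{p\subset Q}|I-U_p|^2$. Let $\mathcal Q$ be the set of unit cubes of the box that contain a plaquette of $\mathcal D_\delta(\mu)$, and set $W:=2^{-d}\beta\sum_{Q\in\mathcal Q}h_Q$.

Given the field on two antipodal coordinate hyperplanes of vertices, the two halves of the torus are independent, and their laws are mirror images. Thus $\mu_M$ is reflection positive through all such hyperplanes. The chessboard estimate~\cite{FILS} then bounds the expectation of a product of non-negative functions of distinct unit cubes. Each factor may be replaced by the $M^d$th root of the expectation of the product of all its reflections.

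The sum of $h_Q$ over all cubes of the torus is $2^{d-2}H$, so
\[
\mu_M(e^W)\le\mu_M\big(e^{\beta H/4}\big)^{|\mathcal Q|/M^d}\le\mathcal Z_M^{-|\mathcal Q|/M^d}\le\beta^{C|\mathcal Q|}\qquad(\beta\ge2).
\]
For the last step, restrict the integral defining $\mathcal Z_M$ to fields with $|I-U_e|\le\beta^{-1/2}$ on every edge.

Jensen's inequality now gives
\[
2^{-d-1}\beta\delta^2|\mathcal Q|\le\mu(W)\le\log\mu(e^W)\le C\beta M^{d-1}+C|\mathcal Q|\log\beta .
\]
For large $\beta$, the last term is at most half of the left side. Hence $|\mathcal Q|\le C\delta^{-2}M^{d-1}$.
\end{proof}

\subsection{Proofs of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:defects}]
Take $\delta$ and $\beta_0$ from Proposition~\ref{prop:localize}, and increase $\beta_0$ so that Lemma~\ref{lem:density} applies. This gives item (2).

For item (1), fix $\beta\ge\beta_0$. For each $L$, let $\nu_L$ and $p_L$ be the measure and the plaquette from Proposition~\ref{prop:localize}. Let $Q_L\subset X_L$ be the cube of side $2\lfloor L/(4n)\rfloor$ centered at a vertex of $p_L$. Identify $Q_L$ with a centered box of $\Z^n$ in such a way that $p_L$ becomes a plaquette $p_*$ that does not depend on $L$.

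Restrict $\nu_L$ to $\Z^3\times Q_L$, untwist, and extend the field by the identity to the rest of $\Z^d$. Call the resulting measure $\mu_L$. It is $\Z^3$-invariant and satisfies $\mu_L(|I-U_{p_*}|)\ge\delta$. For each fixed finite edge set, it satisfies the DLR condition of~\eqref{eq:action} once $L$ is large.

Any weak limit point $\mu$ of $\mu_L$ is therefore a $\Z^3$-invariant Gibbs measure on $\Z^d$. By the Cauchy--Schwarz inequality, $p_*\in\mathcal D_\delta(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be the measure from item (1) of Theorem~\ref{thm:defects}. If it were periodic, its non-empty defect set would have positive density, contrary to item (2).

Suppose that there were only finitely many extremal Gibbs measures. Translations permute them, so a finite-index subgroup would fix each one. That subgroup would then fix every mixture of them, including $\mu$, which is a contradiction.
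\end{proof}

\end{document}
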